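\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\1}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Time-dependent density functional theory with large data]{Long-time behaviour of time-dependent density functional theory with large data}
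\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the long-time asymptotics of the time-dependent Kohn--Sham equation with repulsive self-interactions, in every dimension and for every initial density operator of finite energy and variance. Neither the data nor the couplings are assumed small. We prove scattering in trace norm in the short-range regime, and modified scattering for the critical self-interaction $\lambda_1|x|^{-1}*\rho+\lambda_2\rho^{1/d}$ and for exponents slightly below the critical ones. In rank one this gives large-data modified scattering for the defocusing Schr\"odinger equation with nonlinearity $|u|^{2/d}u$. The main tool is an equipartition inequality obtained from optimal transport.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Kohn--Sham equation}
In time-dependent density functional theory, the state of a gas of particles is a non-negative trace-class operator $\g$ on $L^2(\R^d)$. It evolves by the Kohn--Sham (KS) equation
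\begin{equation}\label{KS}
i\p_t\g=[-\Delta+g(\rho_\g),\g],\qquad \rho_\g(x)=\g(x,x),\qquad \g(0)=\g_0 .
\end{equation}
We take the self-interaction to be the sum of a Hartree term and a local term,
\begin{equation}\label{g}
g(\rho)=\lambda_1\,w*\rho+\lambda_2\rho^\beta,\qquad w(x)=|x|^{-\al}.
\end{equation}
For operators of rank one, \eqref{KS} is the nonlinear Schr\"odinger equation (NLS) $i\p_tu=-\Delta u+g(|u|^2)u$. On a freely dispersing density, the two terms in \eqref{g} have sizes $t^{-\al}$ and $t^{-d\beta}$. The self-interaction is therefore \emph{short-range} if $\al>1$ and $\beta>1/d$, and the exponents $\al=1$, $\beta=1/d$ are \emph{critical}.

Pusateri and Sigal \cite{PS} proved scattering in trace norm for $d\le3$, $\al>1$ and $\beta>1/\min(d,2)$. They assumed that $\g_0$ has more than $d/2$ weights and derivatives, and that the couplings are small in terms of $\g_0$. They conjectured scattering for all $\beta>1/d$ (\cite[Conjecture 1]{PS}), and modified scattering for $\al\le1$, $\beta\le1/d$ (\cite[Conjecture 2]{PS}). Nguyen and You \cite{NY} treated small solutions of the three-dimensional Coulomb problem with $\lambda_2=0$. Kawamoto, Lee, Yang and You \cite{KLYY} then proved the first conjecture, and the critical case of the second, for small data in dimensions two and three. Their method needs $d/2<1+2/d$, that is, $d\le3$.

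The large-data results known to us concern rank one. For repulsive short-range interactions, $L^2$ scattering of data with finite energy and variance is due to Tsutsumi and Yajima \cite{TY} and Hayashi and Tsutsumi \cite{HT}. Xie \cite{Xie} recently proved modified scattering of such data for the repulsive Coulomb Hartree equation in $\R^3$.

Less is known for the critical power $|u|^{2/d}u$. Small data were treated for $d\le3$ by Hayashi and Naumkin \cite{HN}. Deift and Zhou \cite{DZ} treated large data in the integrable defocusing case $d=1$, and Cazenave and Naumkin \cite{CN} treated a class of non-vanishing oscillatory data. Georgiev and Ozawa \cite{GO1} obtained a large-data result for $d\le2$, conditional on the bound $\|u(t)\|_\infty\ls t^{-d/2}$; see also \cite{GO2}. For $\beta<1/d$, the results on the initial value problem that we know of require non-vanishing data; see \cite{HKN} and the introduction of \cite{SW}. For the complementary problem with large prescribed final states we refer to \cite{KM,SW}.

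\subsection{Results}
We assume that the self-interaction is repulsive and energy-subcritical:
\begin{equation}\label{range}
\lambda_1,\lambda_2\ge0,\qquad 0<\al<\min(d,3),\qquad 0<\beta<\frac2{(d-2)_+},
\end{equation}
with $\lambda_1=0$ if $d=1$. We write
\[
b:=d\beta .
\]
A term whose coupling vanishes is omitted everywhere, along with its restriction in \eqref{range}. In case distinctions we then read $\al=2$ if $\lambda_1=0$, and $b=2$ if $\lambda_2=0$.

Let $I^1$ be the trace class and $\mathcal F$ the unitary Fourier transform. For $t\ge1$ put
\[
\omega_a(t):=\int_1^t(2t')^{-a}\,dt'\quad\text{if }a\le1,\qquad \omega_a(t):=0\quad\text{if }a>1 .
\]

\begin{thm}\label{thm:main}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $d\ge1$, and assume \eqref{range} and
\begin{equation}\label{hyp}
b\ge1-\frac{\epsilon_0}{d},\qquad \al\ge\min(1,b).
\end{equation}
Let $\g_0\ge0$ be any operator such that
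\begin{equation}\label{data}
\Tr\big((1+|x|^2-\Delta)\g_0\big)<\infty .
\end{equation}
\begin{itemize}
\item[(i)] Equation \eqref{KS} has a unique global solution, in the sense of Section \ref{sec:prop}.
\item[(ii)] There is a non-negative $\g_\infty\in I^1$ such that, as $t\to\infty$,
\begin{equation}\label{scat}
\big\|\g(t)-e^{it\Delta}e^{-i\Phi(t,-i\n)}\,\g_\infty\, e^{i\Phi(t,-i\n)}e^{-it\Delta}\big\|_{I^1}\to0 .
\end{equation}
Here $n_\infty$ is the density of $\mathcal F\g_\infty\mathcal F^{-1}$, and
\begin{equation}\label{phase}
\Phi(t,\xi)=\lambda_1\omega_\al(t)\,(w*n_\infty)(\xi)+\lambda_2\omega_b(t)\,n_\infty(\xi)^\beta .
\end{equation}
Moreover, $(2t)^d\rho_{\g(t)}(2t\,\cdot)\to n_\infty$ in $L^1$.
\item[(iii)] The norm in \eqref{scat} is $O(t^{-\sigma})$ for some $\sigma>0$, except possibly when $\al=1<b$.
\end{itemize}
\end{thm}

The theorem is deduced from three propositions in Section \ref{sec:strategy}.

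If $\al>1$ and $\beta>1/d$, then $\Phi=0$. Thus for repulsive interactions the scattering theorem of \cite{PS} holds with no smallness, with one weight and one derivative, down to the optimal exponent $1/d$, and in all dimensions. If $\al=1$ and $\beta=1/d$, then $\Phi=\frac12g(n_\infty)\log t$. This is the formula predicted in \cite[Conjecture 2]{PS}, and it now holds for arbitrarily large data, with an algebraic rate. Condition \eqref{hyp} also admits some exponents $\beta<1/d$ and $\al<1$. These belong to that conjecture but are not covered by \cite{KLYY}, even for small data.

The proof gives the following statement in rank one. To our knowledge it is new for every $d\ge2$.

\begin{cor}\label{cor:NLS}
Let $d\ge1$ and $\lambda>0$, and let $u$ solve $i\p_tu=-\Delta u+\lambda|u|^{2/d}u$ with $u(0)\in H^1$ and $xu(0)\in L^2$. Then there are $u_\infty\in L^2$ and $\sigma>0$ such that
\[
\big\|\mathcal Fe^{-it\Delta}u(t)-e^{-\frac{i\lambda}2|\hat u_\infty|^{2/d}\log t}\,\hat u_\infty\big\|_2\ls t^{-\sigma},\qquad t\ge1 .
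\]
\end{cor}

The earlier small-data proofs rest on the decay of $\|\rho_\g\|_\infty$. That bound is not available here, and we replace it by three steps.
\begin{itemize}
\item[(i)] We prove an \emph{equipartition inequality}, which bounds changes of the internal energy $\int\rho^{1+\beta}$ by a time average of the kinetic energy. It comes from differentiating twice, along the flow, the Moreau envelope of the internal energy in the Wasserstein metric. The key point is that the quantum pressure contributes with a favourable sign.
\item[(ii)] Together with the pseudo-conformal law, this gives a hole-filling inequality with absolute constants. The classical bound on the pseudo-conformal energy thereby improves by a power of $t$.
\item[(iii)] We compare the solution with a truncated and rotated copy of its value at a well-chosen time. This turns the gain into strong convergence.
\end{itemize}

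Several of the tools are borrowed. The minimization in (i) is one step of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO}, and the pressure is handled by McCann's displacement convexity \cite{McC}. Second time derivatives of the Wasserstein distance along Euler flows were used by Carrillo, Choi and Tse \cite{CCT}. Differentiating the Monge--Amp\`ere equation twice is a device of Caffarelli \cite{Caf2}, used in integrated form by Kolesnikov \cite{Kol}. Hole filling goes back to Widman \cite{Wid}. Step (iii) adapts the duality argument of \cite{TY} and the amplitude truncation of \cite{Xie}.

\begin{remark}[The sign condition]
Repulsivity cannot be dropped. If $\lambda_1=0$ and $\lambda_2<0$, the NLS ground states $\omega^{1/(2\beta)}Q(\sqrt\omega\,x)$ give stationary solutions of \eqref{KS}, and these violate (ii). For $\beta=1/d$ and $d\ge3$, the trace in \eqref{data} even tends to zero along this family as $\omega\to0$.
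\end{remark}

\begin{remark}[What is not covered]
The small-data results of \cite{PS,KLYY} allow attractive couplings, such as the Dirac exchange term, and they give pointwise decay. The result of \cite{PS} also allows more general kernels and arbitrarily large $\beta$. Theorem \ref{thm:main} does not contain these statements. The constant $\epsilon_0$ is small and has not been optimized. We do not treat the rest of the range in \cite[Conjecture 2]{PS}.
\end{remark}

Section \ref{sec:prop} collects basic properties of \eqref{KS}. Section \ref{sec:strategy} states the main propositions and derives Theorem \ref{thm:main} from them. Sections \ref{sec:equi} and \ref{sec:decay} carry out steps (i) and (ii). Section \ref{sec:den} contains estimates on the density. Section \ref{sec:final} covers global existence and step (iii).

\section{Properties of the KS equation}\label{sec:prop}

\noindent{\bf Half-densities.}
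As in \cite{PS,KLYY}, we work with a square root of $\g$. To a function $\ka=(\ka_n)\in L^2(\R^d;\ell^2)$ we associate the operator $\g_\ka=\sum_n|\ka_n\rangle\langle\ka_n|$. Writing $|\cdot|$ for the norm of $\ell^2$, we have
\begin{equation}\label{trace}
\rho_{\g_\ka}=|\ka|^2,\qquad \|\g_\ka-\g_{\ka'}\|_{I^1}\le(\|\ka\|_2+\|\ka'\|_2)\,\|\ka-\ka'\|_2 .
\end{equation}
By the spectral theorem, \eqref{data} means that $\g_0=\g_{\ka_0}$ for some $\ka_0$ in
\[
\Sigma:=\{\ka\in H^1(\R^d;\ell^2):x\ka\in L^2\}.
\]
By a solution of \eqref{KS} we mean $\g(t)=\g_{\ka(t)}$, where $\ka\in C(\R;\Sigma)$ solves
\begin{equation}\label{KSk}
i\p_t\ka=-\Delta\ka+g(|\ka|^2)\ka,\qquad \ka(0)=\ka_0 .
\end{equation}
Two choices of $\ka_0$ differ by a constant partial isometry of $\ell^2$, and so lead to the same $\g(t)$. (Time runs in the opposite direction in \cite{PS}; this is immaterial.)

\medskip\noindent{\bf Conservation laws.}
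Put $p:=1+\beta$ and
\[
D(\rho):=\frac12\int\rho\,(w*\rho),\qquad P(\rho):=\frac1p\int\rho^p,\qquad \pi(\rho):=\frac\beta p\rho^p .
\]
We call $P$ the internal energy and $\pi$ the pressure.

\begin{prop}\label{prop:GWP}
Assume \eqref{range} and let $\ka_0\in\Sigma$. Then \eqref{KSk} has a unique solution $\ka\in C(\R;\Sigma)$. The mass $m=\|\ka\|_2^2$ and the energy $\|\n\ka\|_2^2+\lambda_1D+\lambda_2P$ are conserved, and
\begin{equation}\label{PC}
\frac d{dt}\Big(\|(x+2it\n)\ka\|_2^2+4t^2(\lambda_1D+\lambda_2P)\Big)=4t\big((2-\al)\lambda_1D+(2-b)\lambda_2P\big).
\end{equation}
Here $D$ and $P$ are evaluated at $|\ka(t)|^2$.
\end{prop}

This is the classical scalar theory. Section \ref{sec:final} explains why it applies to $\ell^2$-valued functions. From now on $m>0$. Implicit constants, and constants called $C$, may depend on the solution and on the parameters of the equation. Constants called \emph{absolute} depend on nothing.

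\section{Strategy and main propositions}\label{sec:strategy}

\subsection{Passing to self-similar variables}
For $t>0$ define $\psi$ by the pseudo-conformal transformation
\begin{equation}\label{transf}
\ka(t,x)=(2it)^{-d/2}e^{i|x|^2/4t}\;\overline{\psi(s,sx)},\qquad s=\frac1{2t}.
\end{equation}
Large times correspond to $s\to0$. We have $\psi\in C((0,\infty);H^1)\cap C^1((0,\infty);H^{-1})$. With $\mu_i:=\lambda_i/2$ and $\rho:=|\psi|^2$,
\begin{equation}\label{psi}
i\p_s\psi=-\tfrac12\Delta\psi+V\psi,\qquad V=\mu_1s^{\al-2}\,w*\rho+\mu_2s^{b-2}\rho^\beta .
\end{equation}
Write $T(s):=\frac12\|\n\psi(s)\|_2^2$, $D(s):=D(\rho(s))$ and $P(s):=P(\rho(s))$. For $a\in\R$ let
\[
E_a(s):=s^{2-a}\big(T+\mu_1s^{\al-2}D+\mu_2s^{b-2}P\big).
\]
The law \eqref{PC} becomes
\begin{equation}\label{Ea}
E_a'(s)=s^{1-a}\big((2-a)T+(\al-a)\mu_1s^{\al-2}D+(b-a)\mu_2s^{b-2}P\big).
\end{equation}
In particular, $E_a$ is non-negative and non-decreasing when $a\le\min(\al,b,2)$.

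The current and the kinetic stress are
\[
j:=\operatorname{Im}\langle\psi,\n\psi\rangle_{\ell^2},\qquad S^{\rm kin}_{kl}:=\operatorname{Re}\langle\p_k\psi,\p_l\psi\rangle_{\ell^2}.
\]
They satisfy $\p_s\rho+\n\cdot j=0$ and $\int\tr S^{\rm kin}=2T$. Expanding $|\xi\cdot\n\psi+(z_2+iz_1)\psi|^2\ge0$ shows that $S=S^{\rm kin}$ obeys
\begin{equation}\label{pos}
S\xi\cdot\xi+\xi\cdot(2z_1j+z_2\n\rho)+(z_1^2+z_2^2)\rho\ge0\qquad\text{for all }\xi\in\R^d,\ z_1,z_2\in\R .
\end{equation}
Where $\rho>0$, this says that $\rho S\ge j\otimes j+\frac14\n\rho\otimes\n\rho$. Condition \eqref{pos} is linear in $(\rho,j,S)$, so it survives averaging over translations.

\subsection{Decay of the kinetic energy and main propositions}
The first proposition concerns general solutions of the hydrodynamic equations
\begin{equation}\label{hydro}
\p_s\rho+\n\cdot j=0,\qquad \p_sj+\n\cdot S+c(s)\n\pi(\rho)=\tfrac14\n\Delta\rho+F .
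\end{equation}

\begin{prop}[Equipartition]\label{prop:equi}
Let $0<\beta\le1$, let $I=[s_0,s_1]$, and let $c>0$ and $A\ge0$ be continuous functions on $I$. Let $0\le\rho\in C(I;W^{1,1}\cap L^p)$, of mass $m>0$, and $j,S,F\in C(I;L^1)$ solve \eqref{hydro} in distributions on $\R^d$. Assume that $S$ is symmetric, that \eqref{pos} holds, and that $|F|\le A\rho$. Put
\[
\Theta(s):=\int\tr S,\qquad \mathsf d(s):=\int_{s_0}^s\sqrt\Theta .
\]
Then, for every $\tau>0$ and $\eta\in C_c^1((s_0,s_1))$,
\begin{equation}\label{equi}
\int_I c\,\eta^2\Big(P(s)-P(s_0)-\frac{\mathsf d(s)^2}{2\tau}\Big)ds\le\int_I\Big(2\eta^2\Theta+\frac\tau c\big(16\eta'^2\Theta+4m\eta^2A^2\big)\Big)ds .
\end{equation}
\end{prop}

No norm of $\rho$ multiplies $\Theta$ in \eqref{equi}. This is what allows large data. To state the resulting decay, set
\[
\cT:=T+\mu_1s^{\al-2}D\quad\text{if }\al>\tfrac{11}{10},\qquad \cT:=T\quad\text{if }\al\le\tfrac{11}{10}.
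\]

\begin{prop}[Improved decay]\label{prop:decay}
There is an absolute constant $\delta\in(0,\frac1{64})$ such that, if $\frac9{10}\le b\le1$ and $\al\ge b$, then
\begin{equation}\label{k}
k(s):=\int_0^s\sigma^{1-b}\,\cT(\sigma)\,d\sigma\ls s^\delta\qquad(0<s\le1).
\end{equation}
Moreover $P$ is bounded on $(0,1]$, and so is $D$ if $\al\le\frac{11}{10}$.
\end{prop}

The identity \eqref{Ea} alone gives only $k(s)\to0$. We now fix
\[
\epsilon_0:=\delta/200,\qquad \epsilon:=\epsilon_0/d,
\]
and assume \eqref{hyp}. The kinetic and short-range energies are collected in
\[
\cN(s):=T+\1_{\al>1}\,\mu_1s^{\al-2}D+\1_{b>1}\,\mu_2s^{b-2}P .
\]

\begin{cor}\label{cor:N}
The following hold for $0<s\le1$.
\begin{itemize}
\item[(a)] $\int_0^1\cN<\infty$. Unless $\al=1<b$, we have $\int_0^s\cN\ls s^\sigma$ for some $\sigma>0$.
\item[(b)] If $\al\le1$, then $D$ is bounded.
\item[(c)] If $b\le1$, then $P$ is bounded and $\int_0^sT\ls s^{\delta/2}$.
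\end{itemize}
\end{cor}

\begin{proof}
Let $b\le1$. By \eqref{k}, $\int_{s/2}^s\cT\ls s^{\delta-(1-b)}\le s^{\delta/2}$, and we sum over dyadic intervals. If $1<\al\le\frac{11}{10}$, the remaining term of $\cN$ is $O(s^{\al-2})$, because $D$ is bounded.

Let $b>1$, so that $\al\ge1$. Then $E_1'\gtrsim\cN$, so $\cN$ is integrable and $E_1$ is bounded on $(0,1]$. If $\al=1$, this bounds $D$. If $\al>1$, take $a=\min(\al,b,2)>1$. Since $E_a$ is bounded, $\cN\ls s^{a-2}$.
\end{proof}

Given a density $\rho_0\in L^1$, define the limiting long-range potential and its phase by
\begin{equation}\label{V0}
V_0(s):=\1_{\al\le1}\,\mu_1s^{\al-2}\,w*\rho_0+\1_{b\le1}\,\mu_2s^{b-2}\rho_0^\beta,\qquad \Phi_0(s):=\int_s^{1/2}V_0(\sigma)\,d\sigma .
\end{equation}

\begin{prop}[Convergence of the profile]\label{prop:conv}
There is $\psi_0\in L^2(\R^d;\ell^2)$ such that, with $\rho_0=|\psi_0|^2$,
\[
\|\psi(s)-e^{i\Phi_0(s)}\psi_0\|_2+\|(e^{is\Delta/2}-1)\psi(s)\|_2\to0\qquad(s\to0).
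\]
Unless $\al=1<b$, the left-hand side is $O(s^\sigma)$ for some $\sigma>0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:NLS}]
Part (i) is Proposition \ref{prop:GWP}. The explicit kernel of $e^{it\Delta}$ and \eqref{transf} give
\[
\mathcal Fe^{-it\Delta}\ka(t)=e^{is\Delta/2}\,\overline{\psi(s)} .
\]
Define $\ka_\infty$ by $\hat\ka_\infty=\overline{\psi_0}$, and put $\g_\infty=\g_{\ka_\infty}$. Then $n_\infty=\rho_0$. The substitution $\sigma=1/(2t')$ shows that $\Phi_0(s)=\Phi(t,\cdot)$. Hence, by Proposition \ref{prop:conv},
\[
\|\mathcal Fe^{-it\Delta}\ka(t)-e^{-i\Phi(t,\cdot)}\hat\ka_\infty\|_2\to0,
\]
with the stated rate. In rank one this gives Corollary \ref{cor:NLS}. In general it gives \eqref{scat} and (iii), by \eqref{trace}. Finally, $(2t)^d\rho_{\g(t)}(2t\,\cdot)=\rho(s)\to\rho_0$ in $L^1$.
\end{proof}

\section{Proof of Proposition \ref{prop:equi}}\label{sec:equi}

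We first work with smooth positive densities on a torus $\TT=\R^d/L\mathbb Z^d$, identified with periodic functions on $\R^d$. Let $W_2$ be the quadratic Wasserstein distance between densities of equal mass.

We use the regularity theorem of Caffarelli \cite{Caf1}, in the periodic form due to Cordero-Erausquin \cite{CE}. \emph{Let $\rho,\nu\in C^{k,\theta}(\TT)$ be positive and of equal mass, where $k\ge0$ and $0<\theta<1$. Then the optimal map from $\rho$ to $\nu$ is unique. It is a diffeomorphism $\n\varphi$, where $\varphi$ is convex, $\varphi-|x|^2/2$ is periodic, and $\varphi\in C^{k+2,\theta'}$ for some $\theta'>0$. Moreover $\nu(\n\varphi)\det\n^2\varphi=\rho$.}

The first lemma is standard in substance. We include a proof because we need positivity and smoothness.

\begin{lemma}\label{lem:JKO}
Let $\rho\in C^\infty(\TT)$ be positive and let $\tau>0$. Among densities with the mass of $\rho$, the functional $\nu\mapsto P(\nu)+\frac1{2\tau}W_2(\rho,\nu)^2$ has a smooth positive minimizer $\nu$. The optimal map $\n\varphi$ from $\rho$ to $\nu$ is smooth. With $B:=\n^2\varphi>0$ and $h:=\nu^\beta$,
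\begin{equation}\label{EL}
\rho=\nu(\n\varphi)\det B,\qquad B^{-1}=\mathrm{Id}+\tau(\n^2h)(\n\varphi).
\end{equation}
\end{lemma}

\begin{proof}
Let $q=p/\beta$ be the exponent conjugate to $p$. For $h\in C(\TT)$ put
\[
Qh(x):=\min_{y\in\R^d}\Big(h(y)+\frac{|x-y|^2}{2\tau}\Big),\qquad \mathcal J(h):=\int\rho\,Qh-\frac1q\int h_+^q .
\]
By Young's inequality, $\mathcal J(h)\le P(\nu')+\frac1{2\tau}W_2(\rho,\nu')^2$ for every competitor $\nu'$.

The function $\tilde h(y)=\max_x\big(Qh(x)-|x-y|^2/2\tau\big)$ satisfies $\tilde h\le h$ and $Q\tilde h\ge Qh$. Its Lipschitz constant is at most $\sqrt d\,L/\tau$. So $\mathcal J$ has an equi-Lipschitz maximizing sequence with $\mathcal J\ge\mathcal J(0)=0$. This sequence is bounded, because $m\max h\ge\frac1q\int h_+^q$ and $q>1$. Hence $\mathcal J$ has a Lipschitz maximizer $h$.

At almost every $x$ the function $Qh$ is differentiable. The minimum defining $Qh(x)$ is then attained only at $y(x)=x-\tau\n Qh(x)$. Varying $h$ gives
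\[
\int f(y(x))\rho(x)\,dx=\int f\,h_+^{1/\beta}\qquad\text{for all }f\in C(\TT).
\]
Thus $y$ pushes $\rho$ forward to $\nu:=h_+^{1/\beta}$, and
\[
\mathcal J(h)=P(\nu)+\frac1{2\tau}\int|x-y(x)|^2\rho .
\]
It follows that $\nu$ is a minimizer and that $y$ is the optimal map.

Let $y_0$ be a minimum point of $h$. Comparing $y(x)$ with $y_0$ in the definition of $Qh$ gives $|x-y(x)|\le|x-y_0|$. Therefore $\int_{|y-y_0|<2r}\nu\ge\int_{|x-y_0|<r}\rho$ for small $r$. Letting $r\to0$ gives $\min\nu=\nu(y_0)\ge2^{-d}\rho(y_0)>0$.

So $\nu$ is positive and Lipschitz, and the regularity theorem applies to $y=\n\varphi$. The first-order condition in $Qh$ reads $\tau\n h=(\n\varphi)^{-1}-\mathrm{id}$. Hence $h$, and with it $\nu$, is as regular as $\varphi$. By iteration all three are smooth. Differentiating the first-order condition gives the second identity in \eqref{EL}.
\end{proof}

The next lemma deals with the two pressures in \eqref{hydro}. Part (b) is the main point of the paper.

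\begin{lemma}\label{lem:sign}
In the setting of Lemma \ref{lem:JKO}, let $0<\beta\le1$ and $\cV:=-\log\rho$.
\begin{itemize}
\item[(a)] For every continuous $\Pi\ge0$,
\[
\int\Pi\,(\tr B-d)\ge P(\rho)-P(\nu)-(d+\beta^{-1})\|\Pi-\pi(\rho)\|_1 .
\]
\item[(b)] $\displaystyle\int\rho\,B:\n^2\cV\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\tr B-d\ge-d$ and $\tr B-d\ge\log\det B\ge\beta^{-1}(1-(\det B)^{-\beta})$. With $\Pi_*=\min(\Pi,\pi(\rho))$, this gives
\[
\int\Pi(\tr B-d)\ge\frac1\beta\int\Pi_*-\frac1\beta\int\pi(\rho)(\det B)^{-\beta}-d\int(\Pi-\Pi_*).
\]
The first term on the right is at least $P(\rho)-\beta^{-1}\|\Pi-\pi(\rho)\|_1$. By \eqref{EL},
\[
\frac1\beta\int\pi(\rho)(\det B)^{-\beta}=\frac1p\int\rho\,\nu(\n\varphi)^\beta=P(\nu).
\]

(b) Let $\cW=-\log\nu$. We write derivatives as subscripts, denote the entries of $B^{-1}$ by $\varphi^{ij}$, and sum over repeated indices. Derivatives of $\cW$ and $h$ are evaluated at $\n\varphi$. Differentiating $\cV=\cW(\n\varphi)-\log\det B$ twice gives
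\begin{equation}\label{MA2}
\cV_{ef}=(B\,\n^2\cW\,B)_{ef}-\mathcal L\varphi_{ef}+\Lambda_{ef},
\end{equation}
where
\[
\mathcal Lu:=\varphi^{ij}u_{ij}-\cW_iu_i,\qquad \Lambda_{ef}:=\tr(B^{-1}B_eB^{-1}B_f).
\]
The matrix $\Lambda$ is the Gram matrix of the symmetric matrices $B^{-1/2}B_eB^{-1/2}$. Hence $\Lambda\ge0$ and $B:\Lambda\ge0$.

The cofactor matrix of $B$ is divergence free, so \eqref{EL} gives $\rho\,\mathcal Lu=\p_i(\rho\varphi^{ij}u_j)$. Consequently
\[
-\int\rho\,\varphi_{ef}\,\mathcal L\varphi_{ef}=\int\rho\,\varphi^{ij}\varphi_{efi}\varphi_{efj}\ge0 .
\]
Multiplying \eqref{MA2} by $\rho\varphi_{ef}$ and integrating, we obtain
\begin{equation}\label{B3}
\int\rho\,B:\n^2\cV\ge\int\rho\,\tr(B^3\,\n^2\cW).
\end{equation}

We now use that $\nu$ is a minimizer. Since $\cW=-\beta^{-1}\log h$, the second identity in \eqref{EL} gives
\[
\n^2\cW\ge-\frac{\n^2h}{\beta h}=\frac{\mathrm{Id}-B^{-1}}{\beta\tau h}.
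\]
Every eigenvalue $z>0$ of $B$ satisfies $(z^3-1)(1-z^{-1})\ge0$. Therefore
\[
\tr(B^3\n^2\cW)\ge\frac{\tr\big(B^3(\mathrm{Id}-B^{-1})\big)}{\beta\tau h}\ge\frac{\tr(\mathrm{Id}-B^{-1})}{\beta\tau h}=-\frac{\Delta h}{\beta h}.
\]
After the change of variables $y=\n\varphi(x)$, the right-hand side of \eqref{B3} is thus at least
\[
-\frac1\beta\int h^{1/\beta-1}\Delta h\,dy=\frac{1-\beta}{\beta^2}\int h^{1/\beta-2}|\n h|^2\,dy\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equi}]
\emph{Step 1: averaging.} Let $G_\ell$ be the normalized Gaussian of width $\ell$. For $f\in L^1(\R^d)$ and $L\ge1$ put
\[
\bar f:=\sum_{n\in\mathbb Z^d}(G_\ell*f)(\cdot+Ln).
\]
The functions $\bar\rho,\bar j,\bar S,\bar F$ and $\Pi:=\overline{\pi(\rho)}\ge0$ are smooth on $\TT$. They solve \eqref{hydro}, with $\Pi$ in place of $\pi(\bar\rho)$. In particular $\bar\rho$, $\bar j$ and all their spatial derivatives are $C^1$ in $s$. We have $\bar\rho>0$. The mass, the function $\Theta$, condition \eqref{pos} and the bound $|F|\le A\rho$ are all preserved.

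Put $e(s):=(d+\beta^{-1})\|\Pi-\pi(\bar\rho)\|_{L^1(\TT)}$. We claim that, if $L\to\infty$ and then $\ell\to0$,
\begin{equation}\label{limit}
P(\bar\rho(s))\to P(\rho(s)),\qquad e(s)\to0,
\end{equation}
for each $s$, with bounds uniform in $s$ in each of the two limits. To see this, fix $\ell$ and work on the cube $[-L/2,L/2]^d$. The differences $\bar\rho-G_\ell*\rho$ and $\Pi-G_\ell*\pi(\rho)$ tend to zero in $L^1$ as $L\to\infty$. The first is also bounded in $L^\infty$, so it tends to zero in $L^p$. Next, as $\ell\to0$, we have $G_\ell*\rho\to\rho$ in $L^p$ and $G_\ell*\pi(\rho)\to\pi(\rho)$ in $L^1$. This proves \eqref{limit}.

It now suffices to prove \eqref{equi} for the averaged quantities, with $2\int c\eta^2e$ added on the right. We drop the bars.

\emph{Step 2: a differential inequality.} Put
\[
u:=\frac j\rho,\qquad R:=S-\rho\,u\otimes u-\frac{\n\rho\otimes\n\rho}{4\rho},\qquad\cV:=-\log\rho .
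\]
By \eqref{pos}, $R\ge0$. The equations give
\begin{equation}\label{Euler}
\rho(\p_su+u\cdot\n u)=-\n\cdot\big(R+\tfrac14\rho\n^2\cV\big)-c\n\Pi+F .
\end{equation}
Since $\int\rho\Delta\cV=\int|\n\rho|^2/\rho$, we also have
\begin{equation}\label{Theta}
\Theta=\int\rho|u|^2+\int\tr\big(R+\tfrac14\rho\n^2\cV\big),\qquad \int\rho|u|^2\le\Theta .
\end{equation}
Consider
\[
f(s):=\min_\nu\Big(\tau P(\nu)+\tfrac12W_2(\rho(s),\nu)^2\Big).
\]
Fix $s_*$, and let $\nu,\varphi,B$ be given by Lemma \ref{lem:JKO} for $\rho(s_*)$. Write
\[
W:=W_2(\rho(s_*),\nu),\qquad \Gamma:=P(\rho(s_*))-P(\nu).
\]
Let $X(s,\cdot)$ be the flow of $u$ with $X(s_*,x)=x$. It pushes $\rho(s_*)$ forward to $\rho(s)$. Therefore
\[
f(s)\le f_*(s):=\tau P(\nu)+\frac12\int|X(s,x)-\n\varphi(x)|^2\rho(s_*,x)\,dx,
\]
with equality at $s=s_*$.

The functions $f_*$ are $C^2$, and their first two derivatives are bounded uniformly in $s$ and $s_*$. Hence $f(s)-Cs^2$ is concave for some $C$. Thus $f$ is twice differentiable almost everywhere, and the singular part of the measure $f''$ is non-positive. At a point $s_*$ of twice differentiability, $f'=f_*'$ and $f''\le f_*''$.

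Put $Y=x-\n\varphi$. This field is periodic, with $\n Y=\mathrm{Id}-B$ and $\int\rho|Y|^2=W^2$. At $s=s_*$ we have $f_*'=\int\rho\,u\cdot Y$. By \eqref{Euler} and \eqref{Theta},
\begin{align*}
f_*''&=\int\rho|u|^2+\int(\mathrm{Id}-B):\big(R+\tfrac14\rho\n^2\cV\big)-c\int\Pi(\tr B-d)+\int F\cdot Y\\
&=\Theta-\int B:R-\frac14\int\rho\,B:\n^2\cV-c\int\Pi(\tr B-d)+\int F\cdot Y .
\end{align*}
Using $B:R\ge0$ and Lemma \ref{lem:sign}, we conclude that at almost every time
\begin{equation}\label{diffineq}
|f'|\le W\sqrt\Theta,\qquad f''\le\Theta-c\,(\Gamma-e)+A\sqrt m\,W .
\end{equation}

\emph{Step 3: integration in time.} Transport along the flow of $u$ gives $W_2(\rho(s),\rho(s_0))\le\mathsf d(s)$. Comparing the minimizer $\nu$ first with $\rho(s)$ and then with $\rho(s_0)$, we find
\begin{equation}\label{Gamma}
W^2\le2\tau\Gamma,\qquad \Gamma\ge P(s)-P(s_0)-\frac{\mathsf d(s)^2}{2\tau}.
\end{equation}
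By the first inequality in \eqref{Gamma},
\[
|\eta|W\big(2|\eta'|\sqrt\Theta+|\eta|A\sqrt m\big)\le\tfrac12c\eta^2\Gamma+\frac\tau c\big(8\eta'^2\Theta+2m\eta^2A^2\big).
\]
So \eqref{diffineq} gives, almost everywhere,
\[
2\eta\eta'f'+\eta^2f''\le\eta^2(\Theta+ce)-\tfrac12c\eta^2\Gamma+\frac\tau c\big(8\eta'^2\Theta+2m\eta^2A^2\big).
\]
The left-hand side has non-negative integral. Indeed, the measure $(\eta^2f')'$ has total mass zero and non-positive singular part. We insert the second inequality in \eqref{Gamma}, integrate, and pass to the limit using \eqref{limit}. This gives \eqref{equi}.
\end{proof}

\section{Proof of Proposition \ref{prop:decay}}\label{sec:decay}

Here $\frac9{10}\le b\le1$, so $\lambda_2>0$ and $\beta\le1$. After multiplying $\psi$ by a constant and changing $\mu_1$, we may assume $\mu_2=1$.

By \eqref{Ea}, $E_b'\ge\frac1{10}s^{1-b}\cT$. Hence $k$ is finite, $k(s)\to0$ as $s\to0$, and $P\le E_b\le E_b(1)$ on $(0,1]$. By the Schwarz inequality,
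\begin{equation}\label{CS}
\int_0^s\sqrt{\cT}\le\big(k(s)\,s^b/b\big)^{1/2}.
\end{equation}

\medskip\noindent\emph{The momentum equation.}
Since $\al<3$ and $\beta\le1/d$, the Sobolev and Hardy--Littlewood--Sobolev inequalities give $V\psi\in C((0,\infty);L^2)$. Mollifying \eqref{psi} in $x$ and passing to the limit, we obtain
\[
\p_sj+\n\cdot S^{\rm kin}=\tfrac14\n\Delta\rho-\rho\n V,
\]
where $\rho\n V$ means $\n(\rho V)-V\n\rho$. For the local term, $\rho\n\rho^\beta=\n\pi(\rho)$.

For $0<\ell\le\infty$ let $w_\ell:=\min(w,\ell^{-\al})$, so that $w_\infty=0$. The remainder $w-w_\ell$ acts through the Irving--Kirkwood stress \cite{IK}:
\[
\rho\n\big((w-w_\ell)*\rho\big)=\n\cdot S^\ell,
\]
where
\[
S^\ell(x):=\frac\al2\int_{|z|<\ell}\int_0^1\frac{z\otimes z}{|z|^{\al+2}}\,\rho(x+(1-\theta)z)\,\rho(x-\theta z)\,d\theta\,dz .
\]
To check this, replace $w$ by $w_{\ell'}$ and test against a vector field $Z$. Then symmetrize in the two variables, write $Z(x)-Z(y)$ as a line integral, and let $\ell'\to0$. The tensor $S^\ell$ is non-negative and continuous in $s$ with values in $L^1$, and
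\[
\int\tr S^\ell=\al D_\ell,\qquad D_\ell:=\frac12\iint_{|x-y|<\ell}w(x-y)\rho(x)\rho(y)\,dx\,dy .
\]
Thus \eqref{hydro} and \eqref{pos} hold with
\[
c=s^{b-2},\qquad S=S^{\rm kin}+\mu_1s^{\al-2}S^\ell,\qquad F=-\mu_1s^{\al-2}\rho\,(\n w_\ell*\rho).
\]

Fix $0<r\le\frac12$, and consider times $s\le2r$. Constants below do not depend on $r$. If $\al>\frac{11}{10}$, we take $\ell=\infty$. Then $F=0$ and $\Theta\le3\cT$.

If $\al\le\frac{11}{10}$, then $d\ge2$, so $2b/p-\al\ge\frac{1.8}{1.45}-1.1>\frac18$. Young's inequality gives, for $\ell\le1$,
\begin{equation}\label{Dl}
D_\ell\le\|w\1_{|z|<\ell}\|_{p/(2\beta)}\,\|\rho\|_p^2\ls\ell^{2b/p-\al}\le\ell^{1/8}.
\end{equation}
In particular $D\le D_1+m^2$ is bounded. In this case we take $\ell=r^{1/8}$, so that $\|\n w_\ell\|_\infty\ls r^{-3/10}$.

In both cases,
\begin{equation}\label{ThA}
\Theta\le3\cT+Cs^{b-2}r^{1/64},\qquad |F|\le A\rho\quad\text{with}\quad A=Cs^{b-2}r^{-3/10}.
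\end{equation}

\medskip\noindent\emph{The energy inequality.}
We claim that, for $0<s_0<s\le2r$,
\begin{equation}\label{enineq}
\tfrac1{10}\big(k(s)-k(s_0)\big)\le s^{2-b}\cT(s)+P(s)-P(s_0)+Cr^{1/64}.
\end{equation}
If $\al>\frac{11}{10}$, this follows by integrating $E_b'\ge\frac1{10}s^{1-b}\cT$.

If $\al\le\frac{11}{10}$, integrating \eqref{Ea} gives
\[
(2-b)\big(k(s)-k(s_0)\big)=\big[\sigma^{2-b}T+P\big]_{s_0}^s+\mu_1\Big\{\big[\sigma^{\al-b}D\big]_{s_0}^s-(\al-b)\int_{s_0}^s\sigma^{\al-b-1}D\,d\sigma\Big\}.
\]
The expression in braces does not change if we subtract the constant $D(s)$ from $D$. It is therefore at most $\sup_{\sigma\le s}|D(\sigma)-D(s)|$. To bound this, split $w=w_\ell+(w-w_\ell)$. The second part contributes $O(r^{1/64})$, by \eqref{Dl}. By the continuity equation and \eqref{CS}, the first part contributes at most
\[
m\|\n w_\ell\|_\infty\int_0^s\|j\|_1\ls r^{-3/10}r^{b/2}\le r^{1/64}.
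\]
This proves \eqref{enineq}.

\medskip\noindent\emph{Hole filling.}
Let $s_0<r$. We apply Proposition \ref{prop:equi} on $[s_0,2r]$ with
\[
\tau=140\,r^b,\qquad \eta(s)=\eta_0(s/r),
\]
where $\eta_0\in C_c^1((1,2))$ is a fixed non-zero function. For $s\in[r,2r]$, \eqref{CS} and \eqref{ThA} give
\[
\mathsf d(s)^2\le\frac{6(2r)^b}b\,k(s)+Cr^{b+1/64},\qquad\text{hence}\qquad \frac{\mathsf d(s)^2}{2\tau}\le\frac{k(s)}{20}+Cr^{1/64}.
\]
Since $k$ is non-decreasing, \eqref{enineq} now yields
\[
\frac{k(r)}{20}-\frac{k(s_0)}{10}\le s^{2-b}\cT(s)+\Big(P(s)-P(s_0)-\frac{\mathsf d(s)^2}{2\tau}\Big)+Cr^{1/64}.
\]
We multiply by $c\eta^2$, integrate, use \eqref{equi} and \eqref{ThA}, and let $s_0\to0$. Up to absolute constants, $\int c\eta^2$ is comparable to $r^{b-1}$, and on $[r,2r]$ we have $\tau/c\le r^2$ and $\tau\eta'^2/c\le1$. Therefore
\[
k(r)\le C_0\,r^{1-b}\int_r^{2r}\cT+Cr^{1/64}+Cr^{b-3/5},
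\]
with an \emph{absolute} constant $C_0$. The last term comes from $A$, and it is $O(r^{1/64})$.

Since $r^{1-b}\int_r^{2r}\cT\le k(2r)-k(r)$, we arrive at
\[
k(r)\le\theta\,k(2r)+Cr^{1/64},\qquad \theta:=\frac{C_0}{1+C_0}<1 .
\]
Choose $\delta\in(0,\frac1{64})$ with $2^\delta\theta<1$. Then $r^{-\delta}k(r)\le2^\delta\theta\,(2r)^{-\delta}k(2r)+C$, and \eqref{k} follows by iteration. \qed

\section{Density and potential estimates}\label{sec:den}

From now on we assume \eqref{hyp}, so that Corollary \ref{cor:N} applies.

\begin{lemma}\label{lem:rho}
As $s\to0$, $\rho(s)$ converges in $L^1$ to a density $\rho_0$. For $s\le\frac12$ and $|z|\le\sqrt s$,
\begin{equation}\label{rhorate}
\|\rho(s)-\rho_0\|_1+\|\rho_0(\cdot-z)-\rho_0\|_1\ls\Big(\int_0^{2s}T\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s_1$ and write $\rho_1=\rho(s_1)$. We first replace $\rho,\rho_1,j$ by their convolutions with a Gaussian. By \eqref{pos}, these satisfy $\int|j|^2/\rho\le2T$ and $\int|\n\rho|^2/\rho\le8T$. Put
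\[
\Xi(s):=\int\frac{(\rho-\rho_1)^2}{\rho+\rho_1}.
\]
The derivative of the integrand with respect to $\rho$ is $1-4\rho_1^2/(\rho+\rho_1)^2$. The continuity equation therefore gives
\[
|\Xi'(s)|\le8\int\frac{|\n\rho|+|\n\rho_1|}{\rho+\rho_1}\,|j|\ls T(s)+T(s_1).
\]
We have $\Xi(s_1)=0$ and $\|\rho-\rho_1\|_1^2\le2m\,\Xi$. Removing the convolution, we get
\[
\|\rho(\sigma)-\rho(s_1)\|_1^2\ls\int_0^{s_1}T+s_1T(s_1)\qquad(\sigma\le s_1).
\]
Given $s$, choose $s_1\in[s,2s]$ with $s_1T(s_1)\le2\int_0^{2s}T$. This shows that $\rho(s)$ is Cauchy in $L^1$. It also bounds $\|\rho(s)-\rho_0\|_1$ and $\|\rho(s_1)-\rho_0\|_1$ as required. Finally,
\[
\|\rho_0(\cdot-z)-\rho_0\|_1\le2\|\rho_0-\rho(s_1)\|_1+|z|\,\|\n\rho(s_1)\|_1,
\]
and $\|\n\rho(s_1)\|_1\ls T(s_1)^{1/2}$.
\end{proof}

Split the potential in \eqref{psi} as $V=V_{\rm lr}+V_{\rm sr}$. The long-range part $V_{\rm lr}$ contains the Hartree term if $\al\le1$, and the local term if $b\le1$. Define $V_0$ by \eqref{V0}, with $\rho_0$ from Lemma \ref{lem:rho}. The next lemma replaces both $V_{\rm lr}$ and $V_0$ by a single Lipschitz potential.

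\begin{lemma}\label{lem:U}
For $0<s\le1$ there are real functions $U(s)$, locally bounded in $s$ with values in $W^{1,\infty}$, such that
\begin{equation}\label{U1}
\|\n U(s)\|_\infty\ls s^{-5/4},
\end{equation}
and the following holds. If $M\ge1$, $0\le f\le M$ and $\|f\|_2^2\le m$, then
\begin{equation}\label{U2}
\int|V_{\rm lr}(s)-U(s)|\sqrt{\rho(s)}\,f+\int|V_0(s)-U(s)|\,f^2\ls M^2s^{\epsilon-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=s^{1/20}$. Let $\chi_\ell$ be a standard mollifier supported in $|z|\le\ell$, and set
\[
U(s):=\1_{\al\le1}\,\mu_1s^{\al-2}\,w_\ell*\rho_0+\1_{b\le1}\,\mu_2s^{b-2}\,\chi_\ell*\rho_0^\beta .
\]
When they are present, the factors $s^{\al-2}$ and $s^{b-2}$ are at most $s^{-1-\epsilon}$. The gradient of each convolution is $O(\ell^{-2})$; for the second we use $\rho_0^\beta\in L^{1/\beta}$ and $d\beta\le1$. This gives \eqref{U1}. For \eqref{U2}, it suffices to bound the contribution of each term, without its time factor, by $CM^2s^{2\epsilon}$.

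\emph{The Hartree term.} Here $d\ge2$ and $\al\le1$, so $\|w-w_\ell\|_1\ls\ell$. Since $\int_0^1T<\infty$, the continuity equation gives
\[
\|w_\ell*(\rho(s)-\rho_0)\|_\infty\ls\ell^{-2}\int_0^s\|j\|_1\ls s^{2/5}.
\]
For $\tilde\rho=\rho(s)$ or $\tilde\rho=\rho_0$, we have $\int\big((w-w_\ell)*\tilde\rho\big)f^2\ls M^2\ell$. By the Schwarz inequality and the boundedness of $D$,
\[
\int\big((w-w_\ell)*\rho\big)\sqrt\rho\,f\ls D^{1/2}M\ell^{1/2}\ls Ms^{1/40}.
\]
These bounds suffice, since $2\epsilon\le\frac1{40}$.

\emph{The local term.} Here $\beta\le1$. By Corollary \ref{cor:N}(c) and Fatou's lemma, $\rho(s)$ and $\rho_0$ are bounded in $L^p$. Let $Z$ be either $\rho(s)^\beta-\chi_\ell*\rho_0^\beta$ or $\rho_0^\beta-\chi_\ell*\rho_0^\beta$. We use $|x^\beta-y^\beta|\le|x-y|^\beta$, together with \eqref{rhorate} at the times $s$ and $\ell^2$ and Corollary \ref{cor:N}(c). This gives
\[
\|Z\|_{1/\beta}\ls s^{\beta\delta/40},\qquad \|Z\|_{p/\beta}\ls1 .
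\]
By interpolation, $\|Z\|_q\ls s^{\beta\delta/80}$, where $\frac1q=\frac\beta2+\frac\beta{2p}$. Now $\frac1q+\frac1{2p}+\frac{1-\beta}2=1$ and $\|f\|_{2/(1-\beta)}\ls M$. H\"older's inequality therefore gives
\[
\int|Z|\sqrt\rho\,f\ls Ms^{\beta\delta/80},\qquad \int|Z|f^2\ls M^2s^{\beta\delta/40}.
\]
Finally, $\beta\ge\frac9{10d}$ implies $\beta\delta/80\ge\delta/(100d)=2\epsilon$.
\end{proof}

\section{Global existence and modified scattering}\label{sec:final}

\begin{proof}[Proof of Proposition \ref{prop:GWP}]
For scalar functions this is classical; see \cite{Kato} and \cite[Chapters 4, 6 and 7]{Caz}. We check that the ingredients of Kato's argument hold for $\ell^2$-valued functions.

The Strichartz estimates hold, because unitarity and the $L^1\to L^\infty$ bound for $e^{it\Delta}$ do. Put
\[
N_1(\ka)=(w*|\ka|^2)\ka,\quad r_1=\frac{4d}{2d-\al},\qquad N_2(\ka)=|\ka|^{2\beta}\ka,\quad r_2=2p .
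\]
By \eqref{range}, $2<r_i<2d/(d-2)_+$. On bounded subsets of $H^1$, the H\"older, Sobolev and Hardy--Littlewood--Sobolev inequalities give
\begin{gather*}
\|N_i(\ka)-N_i(\ka')\|_{r_i'}\ls\|\ka-\ka'\|_{r_i},\\
\|\n N_i(\ka)\|_{r_i'}\ls\|\n\ka\|_{r_i},\qquad \|xN_i(\ka)\|_{r_i'}\ls\|x\ka\|_{r_i}.
\end{gather*}
The proofs involve only the pointwise norms $|\ka|$, $|\ka'|$, $|\n\ka|$ and $|\ka-\ka'|$, so they are the same as in the scalar case.

The contraction argument then gives a unique local solution in $C(\Sigma)$. Its lifespan depends only on $\|\ka_0\|_{H^1}$, and $\ka$, $\n\ka$, $x\ka$ lie locally in the Strichartz spaces. For such solutions, the conservation laws and \eqref{PC} follow from Duhamel's formula by the computation of \cite{Oz}, summed over the components $\ka_n$. No compactness is used in these arguments. Since $\lambda_1,\lambda_2\ge0$, the mass and energy bound the $H^1$ norm, and the solution is global.
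\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
Let $0<r\le\frac12$ and $N(r):=\int_0^{2r}\cN$. By Corollary \ref{cor:N}, $N(r)\to0$ as $r\to0$. Choose $s_1\in[r,2r]$ with
\begin{equation}\label{good}
s_1\cN(s_1)\le2N(r).
\end{equation}

\emph{The comparison function.} Put $M:=r^{-\epsilon/4}$ and
\[
\zeta_1:=\psi(s_1)\min\big(1,M/|\psi(s_1)|\big).
\]
The radial retraction of $\ell^2$ onto a ball is $1$-Lipschitz, so $\|\n\zeta_1\|_2^2\le2T(s_1)$. The function $f:=|\zeta_1|$ satisfies $f\le\min(M,\sqrt{\rho(s_1)})$. By Lemma \ref{lem:rho}, as $r\to0$,
\begin{equation}\label{trunc}
\varkappa(r)^2:=\|\psi(s_1)-\zeta_1\|_2^2\le\int\big(\rho(s_1)-M^2\big)_+\to0 .
\end{equation}
For $s\le s_1$ define
\[
\zeta(s):=e^{i\vartheta(s)}\zeta_1,\qquad \vartheta(s):=\int_s^{s_1}U(\sigma)\,d\sigma .
\]
Then $\zeta$ is locally Lipschitz in $s$ with values in $H^1$, and $i\p_s\zeta=U\zeta$. By \eqref{U1},
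\begin{equation}\label{gradz}
\|\n\zeta(s)\|_2^2\ls T(s_1)+s^{-1/2}.
\end{equation}

\emph{The distance to the solution.} The $L^2$ norms of $\psi$ and $\zeta$ are constant. By \eqref{psi},
\[
\Big|\frac d{ds}\|\psi-\zeta\|_2^2\Big|\le\|\n\zeta\|_2\|\n\psi\|_2+2\int|V_{\rm lr}-U|\sqrt\rho\,f+2\int V_{\rm sr}\sqrt\rho\,f .
\]
We integrate the three terms over $(0,s_1)$. By \eqref{good} and \eqref{gradz}, the first gives $O(N(r)+r^{1/2})$. By \eqref{U2}, the second gives $O(M^2r^\epsilon)=O(r^{\epsilon/2})$.

For the third we use $2\sqrt{\rho(s)}\,f\le\rho(s)+\rho(s_1)$. The positive definiteness of $w$ and Young's inequality give
\[
\int(w*\rho(s))\rho(s_1)\le D(s)+D(s_1),\qquad \int\rho(s)^\beta\rho(s_1)\ls P(s)+P(s_1).
\]
The time factors $s^{\al-2}$ and $s^{b-2}$ occur in $V_{\rm sr}$ only when they are integrable at zero. So the third term gives $O(N(r)+s_1\cN(s_1))=O(N(r))$.

Altogether,
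\begin{equation}\label{close}
\sup_{s\le s_1}\|\psi(s)-\zeta(s)\|_2^2\ls\mathcal R(r)^2:=\varkappa(r)^2+N(r)+r^{\epsilon/2},
\end{equation}
and $\mathcal R(r)\to0$ as $r\to0$.

\emph{The limit.} Since $|e^{ix}-e^{iy}|^2\le2|x-y|$, estimate \eqref{U2} gives
\[
\big\|\zeta(s)-e^{i(\Phi_0(s)-\Phi_0(s_1))}\zeta_1\big\|_2^2\le2\int_0^{s_1}\!\!\int|U-V_0|\,f^2\ls r^{\epsilon/2}.
\]
Combining this with \eqref{close}, we obtain
\[
\sup_{s\le r}\big\|e^{-i\Phi_0(s)}\psi(s)-e^{-i\Phi_0(s_1)}\zeta_1\big\|_2\ls\mathcal R(r).
\]
Hence $e^{-i\Phi_0(s)}\psi(s)$ is Cauchy in $L^2$ as $s\to0$. Its limit $\psi_0$ satisfies $|\psi_0|^2=\rho_0$ and
\[
\|\psi(r)-e^{i\Phi_0(r)}\psi_0\|_2\ls\mathcal R(r).
\]
Moreover, by \eqref{good}, \eqref{gradz} and \eqref{close},
\[
\|(e^{ir\Delta/2}-1)\psi(r)\|_2\le2\|\psi(r)-\zeta(r)\|_2+\sqrt r\,\|\n\zeta(r)\|_2\ls\mathcal R(r).
\]

\emph{The rate.} Exclude the case $\al=1<b$. By Corollary \ref{cor:N}(a), $N(r)$ is bounded by a positive power of $r$, and it remains to treat $\varkappa$. If $b\le1$, then \eqref{trunc} gives
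\[
\varkappa(r)^2\le M^{-2\beta}\int\rho(s_1)^p\ls r^{\beta\epsilon/2}.
\]
If $\al>1$ and $b>1$, then $V_{\rm lr}=V_0=U=0$, and the bound $f\le M$ is never used. We may then take $\zeta_1=\psi(s_1)$, so that $\varkappa=0$.
\end{proof}

\end{document}
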